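\documentclass{amsart}
\usepackage{amssymb,amsmath}

\def\FF{{\mathbb F}}
\def\LL{{\mathbb L}}
\def\DD{{\mathbb D}}
\def\QQ{{\mathbb Q}}
\def\ZZ{{\mathbb Z}}
\def\cA{{\mathcal A}}
\def\cB{{\mathcal B}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cP{{\mathcal P}}
\def\cX{{\mathcal X}}
\def\cY{{\mathcal Y}}
\def\cZ{{\mathcal Z}}
\def\alg{\mathrm{alg}}
\def\<{\langle}
\def\>{\rangle}
\DeclareMathOperator{\trdeg}{trdeg}
\DeclareMathOperator{\dlog}{dlog}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tors}{Tors}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[equation]{Remark}
\newtheorem{ex}[equation]{Example}

\begin{document}
\title{Torsion values in ordinary abelian schemes}
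\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the relative Manin--Mumford conjecture for prime-to-$p$ torsion in ordinary abelian schemes in characteristic $p$, over a base of any dimension. All exceptions are explained by quotients that come from finite fields. We also prove the converse density theorem, and obtain a necessary and sufficient condition for a multiple of a section to have a dense set of prime-to-$p$ torsion values. For curves in products of elliptic curves we treat torsion of all orders. The proofs combine an Ax--Schanuel theorem for infinitely $p$-divisible points with the lifting of torsion loci of the expected dimension from finite fields.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

The torsion multisections of an abelian scheme of relative dimension $g$ have codimension $g$. One therefore expects that a sufficiently general section takes torsion values on a dense set only if the base has dimension at least $g$. In characteristic zero this is the relative Manin--Mumford conjecture \cite{Pink}. It was proved for curves in a series of papers by Masser, Zannier and Corvaja, including \cite{MZ10,MZ14,CMZ}, and in general by Gao and Habegger \cite{GH}. The opposite problem, of producing torsion values when the base is large, was solved by Andr\'e, Corvaja and Zannier \cite{ACZ} and Gao \cite{Gao}.

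In characteristic $p$ the expectation fails, because every point of an abelian variety over a finite field is torsion. For subvarieties of a single abelian variety, finite fields account for all of the exceptions, by theorems of Hrushovski \cite{Hru} for prime-to-$p$ torsion and of Pink--R\"ossler \cite{PR} and Scanlon \cite{Sca} in general. We show that the same is true for prime-to-$p$ torsion in arbitrary families of ordinary abelian varieties.

Let $K$ be an algebraically closed field of characteristic $p$, and let $k\subset K$ be the algebraic closure of $\FF_p$. Let $X$ be an irreducible variety over $K$, and let $\cA\to X$ be an abelian scheme of relative dimension $g$ whose geometric generic fiber $A$ is ordinary. We fix a section $s$ that \textbf{generates} $A$, meaning that no nonzero multiple of $s$ lies in a proper abelian subvariety. Any section can be put in this form by passing to a multiple and to an abelian subscheme over a generically finite cover. A subvariety of an abelian scheme is treated by taking the subvariety itself as the base. We write $\Tors(s)$ for the set of $x\in X(K)$ such that $s(x)$ is torsion, and $\Tors'(s)$ for the subset where the order is prime to $p$.

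For an abelian subvariety $B\subset A$, choose a polarization and a level structure on $A/B$. The pair $(A/B,s)$ then gives a point in a universal abelian variety over $K$, and we write $X_B$ for its closure. Neither the dimension of $X_B$ nor the property of being defined over $k$ depends on the choices.

\begin{thm}\label{basic}
Suppose $\dim X<g$ and $\Tors'(s)$ is Zariski dense. Then $X_B$ is defined over $k$ for some $B\neq A$.
\end{thm}

\noindent Thus a dense set of unexpected torsion values forces a nonzero quotient of the family, with its section, to come from a finite field. We know of no earlier theorem of this kind for general families of abelian varieties. The proofs in characteristic zero depend on real analytic Betti coordinates. In characteristic $p$ there are results on unlikely intersections for curves in powers of the multiplicative and additive groups \cite{Mas,BrM}.

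The conclusion of Theorem~\ref{basic} does not imply density, and neither does the inequality $\dim X\geq g$. For an exact criterion, say that $B$ is \textbf{extremal} if it minimizes
\[
\dim B+\dim X_B .
\]
In characteristic zero this minimum is half the generic rank of the Betti map \cite{Gao}.

\begin{thm}\label{main}
The following are equivalent.
\begin{enumerate}
\item The set $\Tors'(p^ms)$ is Zariski dense in $X$ for some $m\geq 0$.
\item There is an extremal $B$ such that $X_B$ is defined over $k$.
\end{enumerate}
\end{thm}

\noindent If $\dim X<g$ then $A$ is not extremal, as one sees by comparing it with $B=0$. So Theorem~\ref{basic} follows. At the other extreme, $X_A$ is a point defined over $k$, and we obtain the analogue of the density theorem of \cite{ACZ,Gao}.

\begin{cor}\label{density}
Suppose $\dim X_B\geq \dim A/B$ for every $B$. Then $\Tors(s)$ is Zariski dense in $X$.
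\end{cor}

In the setting first studied by Masser and Zannier, we also control torsion of order divisible by arbitrarily large powers of $p$.

\begin{thm}\label{elliptic}
Suppose $X$ is a curve and $\cA$ is a product of $g\geq 2$ elliptic schemes. If $\Tors(s)$ is infinite then $X_0$ is defined over $k$.
\end{thm}

There are two parts to the proof of Theorem~\ref{main}. The first is a transcendence theorem. A torsion point of order prime to $p$ is infinitely $p$-divisible, and this property survives in an ultraproduct, where the point is no longer torsion. Infinite $p$-divisibility plays the role that constancy of the Betti coordinates plays over the complex numbers.

\begin{thm}\label{ax-schanuel}
Let $\LL$ be a separably closed field of characteristic $p$, and let $\FF=\bigcap_n\LL^{p^n}$. Let $A$ be an ordinary abelian variety of dimension $g$ over a finitely generated subfield $L_0\subset\LL$, and let $s\in A(L_0)$ be a generating point that lies in $p^nA(\LL)$ for all $n$. If no quotient $(A/B,s)$ with $B\neq A$ is defined over $\FF$, then
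\[
\trdeg(L_0\FF/\FF)\geq g+e,
\]
where $e$ is the dimension of the span of $dL_0$ in $\Omega^1_\LL$.
\end{thm}

\noindent In Section~\ref{sec:ax} we adapt the differential argument of Ax \cite{Ax} to $p$-adically completed multiplicative groups; Kowalski \cite{Kow} proved related statements for formal groups. This reduces the theorem to a question about $\ZZ_p$-linear relations among Kummer classes. We answer that question in Section~\ref{sec:kummer}, using D'Addezio's theorem on minimal slopes \cite{DA}.

The second part, in Section~\ref{sec:torsion}, is geometric. We spread $X$ out to a family of varieties over $k$, and use the transcendence theorem to bound the dimensions of torsion loci, both in the total space and in the fibers. Every closed point of the total space lies on a torsion locus. Condition (2) is exactly what is needed for these loci to meet the special fibers properly, and hence to lift to the generic fiber.

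\begin{rem}
Two cases are left open. We do not treat families whose generic fiber is not ordinary. Also, outside the setting of Theorem~\ref{elliptic}, we do not prove that condition (2) is necessary for density of the full set $\Tors(s)$.
\end{rem}

\section{Preliminaries}

All fields are regarded as subfields of a sufficiently large algebraically closed field $\Omega$ of characteristic $p$. A \textbf{pair} $(A,s)$ is an ordinary abelian variety with a point. The abelian subvariety generated by $s$ is the smallest one that contains a nonzero multiple of $s$.

\subsection{Fields of definition}\label{sec:definition}
Choose a polarization on $A$ and a full level structure, of level at least $3$ and prime to $p$. Then $(A,s)$ is a point of the universal abelian variety over a fine moduli scheme. Let $k\<A,s\>$ be the algebraic closure of the residue field of this point.

\begin{lem}\label{lem:field}
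The field $k\<A,s\>$ is the smallest algebraically closed field over which $(A,s)$ is defined. If $f:A\to A'$ is a surjective homomorphism and $n\geq1$, then $k\<A',nf(s)\>\subset k\<A,s\>$, with equality if $f$ is an isogeny.
\end{lem}

\begin{proof}
Suppose $A$ is defined over an algebraically closed field $F$. Then so are its polarizations, torsion points and abelian subvarieties, and this gives the first claim. A finite subgroup scheme of an ordinary abelian variety is the product of a constant group and a diagonalizable group, so these subgroups are defined over $F$ as well. Hence so is every quotient of $A$, which gives the inclusion. For the equality, use an isogeny in the opposite direction, and note that $s$ is an $F$-point whenever a nonzero multiple of it is.
\end{proof}

For a generating pair $(A,s)$ and an algebraically closed field $F$, put
\[
d_F(B)=\trdeg\big(F\cdot k\<A/B,s\>\,/\,F\big),\qquad
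\rho_F=\min_B\,\big(\dim B+d_F(B)\big).
\]
In the setting of the introduction, $\dim X_B=d_K(B)\leq d_k(B)$, and equality holds if and only if $X_B$ is defined over $k$. Therefore condition (2) of Theorem~\ref{main} is equivalent to
\begin{equation}\label{eq:rho}
\rho_K=\rho_k .
\end{equation}
The inequality $\rho_K\leq\rho_k$ always holds.

\subsection{Completed multiplicative groups}
For a field $L$, let
\[
\widehat L=\varprojlim L^\times/L^{\times p^n},
\]
written additively. This is a complete, torsion-free $\ZZ_p$-module, and $\dlog$ embeds $\widehat L/p\widehat L$ in $\Omega^1_L$. A finite purely inseparable extension $L\subset L'$ induces an injection $\widehat L\to\widehat{L'}$, since a power of Frobenius maps $L'$ back into $L$. Recall Cartier's theorem that a closed $1$-form is of the form $\dlog w$ if and only if it is fixed by the Cartier operator.

By a \textbf{closed function field} over an algebraically closed field $F$, we mean the separable closure $L$ of a finitely generated extension of $F$. Its largest perfect subfield is $F$, and $\dim\Omega^1_L=\trdeg(L/F)$.

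\begin{lem}\label{lem:monomials}
Let $a=(a_1,\dots,a_r)$ be $p$-independent elements of $L$, and let $m\geq n\geq1$. If $w\in L^\times$ and $w^{1/p^n}\in L(a^{1/p^m})$, then
\[
\dlog w=\sum c_i\dlog a_i,\qquad\text{with } c_i\in L^{p^n}(a).
\]
\end{lem}

\begin{proof}
Extend $a$ to a $p$-basis. The fields $L^{1/p^n}$ and $L(a^{1/p^m})$ are spanned over $L$ by subsets of the resulting monomial basis of $L^{1/p^m}$, and their intersection is $L(a^{1/p^n})$. So $w$ lies in $L^{p^n}(a)$, which is stable under the derivations $a_i\,\partial/\partial a_i$.
\end{proof}

\subsection{The Kummer pairing}\label{sec:pairing}
Let $(A,s)$ be a pair over a separably closed field $L$. Let $M$ be the $p$-divisible group of the $1$-motive $[\ZZ\to A]$ defined by $s$. It is an extension
\[
0\to A[p^\infty]\to M\to\QQ_p/\ZZ_p\to0,
\]
and the fiber of $M[p^n]$ over $1/p^n$ is the scheme of solutions of $p^na=s$. The connected part $M^0=A[p^\infty]^0$ is of multiplicative type. Let $\Xi_A=\Hom(M^0,\mu_{p^\infty})$, a free $\ZZ_p$-module of rank $\dim A$. The Tate modules of the \'etale quotients form an exact sequence
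\[
0\to T_A\to T_M\xrightarrow{\ \deg\ }\ZZ_p\to0 .
\]
For $\tau\in T_M$, the fiber of $M[p^n]$ over $\tau \bmod p^n$ is a torsor under $M^0[p^n]$. Pushing it forward by $\chi\in\Xi_A$ gives a class in $H^1(L,\mu_{p^n})=L^\times/L^{\times p^n}$. In the limit we get a bilinear pairing
\[
\<\ ,\ \>:T_M\times\Xi_A\to\widehat L .
\]
It is compatible with all homomorphisms of separably closed fields, and is additive for products of pairs. For elliptic curves, these classes appear in Voloch's $p$-descent \cite{Vol}. The restriction of the pairing to $T_A$ gives the Serre--Tate parameters of $A$, and we write $Q(A)\subset\widehat L$ for their $\ZZ_p$-span.

An element $\tau$ of degree $1$ is the same as a compatible system of $p$-power division points of $s$ in $A(\Omega)$, and $\<\tau,\Xi_A\>=0$ if and only if all of these points are $L$-rational. There are finitely many division points at each level, so such a $\tau$ exists whenever $s\in\bigcap_n p^nA(L)$.

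\section{Logarithmic forms and perfect subfields}\label{sec:ax}

Here we bound the number of independent classes in $\widehat L$ that can vanish in an extension $\LL$. We write $e(L,\LL)$ for the dimension of the span of $dL$ in $\Omega^1_\LL$.

\begin{prop}\label{prop:ax}
Let $L$ be a closed function field over $F$, and let $\LL$ be an extension of $L$. Suppose that every element of $\bigcap_n\LL^{p^n}$ that is algebraic over $L$ lies in $F$. Then the kernel of $\widehat L\to\widehat\LL$ has rank at most $\trdeg(L/F)-e(L,\LL)$.
\end{prop}

\begin{proof}
Let $u_1,\dots,u_h$ be independent elements of the kernel. Let $L_n\subset\LL$ be obtained from $L$ by adjoining the $p^n$th roots of representatives of the $u_i$ modulo $p^n$. This field does not depend on the representatives, and $L_n=L\cdot L_{n+1}^p$. Hence
\[
[L_{n+1}:L_n]\leq[L_{n+2}:L_{n+1}]\leq p^h,
\]
and these degrees have a constant value $p^r$ for $n\geq n_0$. Replace $L$ by $L_{n_0}$ and $u_i$ by $u_i/p^{n_0}$. This preserves the hypotheses and the independence of the $u_i$, and does not decrease $e(L,\LL)$. So we may assume that $[L_n:L]=p^{nr}$ for all $n$.

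The forms $\dlog u_i$ then span a subspace of dimension $r$ in $\Omega^1_L$, say with basis $\dlog u_1,\dots,\dlog u_r$. They vanish in $\Omega^1_\LL$, so
\[
r\leq\trdeg(L/F)-e(L,\LL).
\]
It remains to prove that $h\leq r$. Representatives of $u_1,\dots,u_r$ are $p$-independent, so their $p^n$th roots generate an extension of degree $p^{nr}$, which must be all of $L_n$. Let $L_\infty=\bigcup L_n$, and let $N$ be the kernel of $\widehat L\to\widehat{L_\infty}$. It is a saturated submodule containing every $u_i$.

Let $w\in N$. Apply Lemma~\ref{lem:monomials} to a representative of $w$ modulo $p^n$ and to representatives $a_1,\dots,a_r$ of $u_1,\dots,u_r$ modulo $p^m$, with $m$ large. It gives
\[
\dlog w=\sum_{i=1}^r c_i\dlog u_i,\qquad c_i\in L^{p^n}(a)\subset\LL^{p^n}.
\]
The coefficients $c_i$ do not depend on $n$, so they lie in $F$. Applying the Cartier operator gives $c_i^{1/p}=c_i$, and hence $c_i\in\FF_p$. Thus $w$ is congruent modulo $p\widehat L$ to an integer combination of $u_1,\dots,u_r$. Since $N$ is saturated, this shows that
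\[
N=\ZZ_pu_1+\dots+\ZZ_pu_r+pN .
\]
Iterating, we find that $u_1,\dots,u_r$ generate $N$. Therefore $h\leq r$.
\end{proof}

We also need to identify the classes that vanish when the field of constants is enlarged.

\begin{prop}\label{prop:constants}
Let $L$ be a closed function field over $k$, and let $F$ be an algebraically closed subfield of $L^{\alg}$. Let $\sigma$ be an automorphism of $\Omega$ that fixes $F$ pointwise, and let $L'$ be the separable closure of $L\cdot\sigma L$. If $w\in\widehat L$ vanishes in $\widehat{LF}$, then $w=\sigma w$ in $\widehat{L'}$.
\end{prop}

\begin{proof}
Choose a separating transcendence basis $x$ of $LF$ over $F$, with entries in $L$. There is a closed function field $F_0$ over $k$, with algebraic closure $F$, such that $L_1=LF_0$ is the separable closure of $F_0(x)$. Indeed, $L$ is separable over a finitely generated field, and $F_0$ need only contain the coefficients of separable equations for the generators of that field over $F(x)$. The extension $L'\subset L'F_0$ is finite and purely inseparable. So it suffices to show that the kernel $N$ of $\widehat{L_1}\to\widehat{LF}$ is the image of $\widehat{F_0}$.

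Let $y$ be a $p$-basis of $F_0$. Then $(y,x)$ is a $p$-basis of $L_1$, and $LF=L_1(y^{1/p^\infty})$. For $w\in N$, Lemma~\ref{lem:monomials} gives $\dlog w=\sum c_i\dlog y_i$, with
\[
c_i\in L_1\cap\bigcap_n(LF)^{p^n}=L_1\cap F=F_0 .
\]
The de Rham complex of $F_0$ embeds in that of $L_1$, compatibly with the Cartier operator. By Cartier's theorem, $\dlog w=\dlog f$ for some $f\in F_0^\times$. Since $N$ is saturated and contains $\widehat{F_0}$, we get $N=\widehat{F_0}+pN$. The claim follows by completeness.
\end{proof}

\section{Independence of Kummer classes}\label{sec:kummer}

The main result of this section says that every linear relation among Kummer classes is explained by an abelian subvariety, even if Serre--Tate parameters are allowed to appear in the relation.

\begin{thm}\label{thm:kummer}
Let $(A,s)$ be a pair over a closed function field $L$ over $k$, and let $D\subset A$ be the abelian subvariety generated by $s$. Let $\tau\in T_M$ have degree $1$, and let $\chi\in\Xi_A$. If $\<\tau,\chi\>\in Q(A)$, then $\chi$ is trivial on $D[p^\infty]^0$.
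\end{thm}

\noindent The use of crystalline monodromy to study relations among Serre--Tate coordinates goes back to Chai; see also Jiang \cite{Jia}. The passage from a $1$-motive to an idempotent in $\End(A)\otimes\QQ_p$ follows Ambrosi's work on perfect points \cite{Amb}.

\subsection{Results on isocrystals}
Let $S$ be a smooth, geometrically connected variety over a finite field, with function field $L_0$. Let $\cA\to S$ be an ordinary abelian scheme with generic fiber $A$, and let $M$ be the $p$-divisible group over $S$ attached to a section. For a $p$-divisible group $G$ over $S$, write $\DD(G)$ for the Dieudonn\'e $F$-isocrystal of its Cartier dual. The functor $\DD$ is covariant and exact. It takes groups of multiplicative type to isocrystals of slope $0$, and \'etale groups to isocrystals of slope $1$. We use the following results.

\begin{enumerate}
\item[(a)] The functor $\DD$ is fully faithful on $p$-divisible groups over $S$ up to isogeny \cite{BM}. Over $L_0$ we have $\End(A)\otimes\ZZ_p=\End(A[p^\infty])$ \cite[Theorem~2.6]{dJ}.
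\item[(b)] The functor from overconvergent to convergent $F$-isocrystals on $S$ is fully faithful \cite{Ked}. The $F$-isocrystal $\DD(\cA[p^\infty])$ is overconvergent \cite{Et}, and is semisimple in the overconvergent category (\cite{Pal}; see also \cite{Amb,DA} for bases of higher dimension). After shrinking $S$ if necessary, $\DD(M)$ is also overconvergent \cite{Amb}.
\item[(c)] Let $\cM$ be an overconvergent $F$-isocrystal on $S$ with constant slopes, and let $\cN$ be a subobject of the underlying convergent $F$-isocrystal. Let $\overline\cN$ be the smallest overconvergent subobject of $\cM$ containing $\cN$. Then $\cN$ and $\overline\cN$ have the same subobject of minimal slope.
\end{enumerate}

\noindent Statement (c) is D'Addezio's theorem on $\dagger$-hulls \cite{DA}, which extends work of Tsuzuki \cite{Tsu}.

\subsection{Relations and abelian subvarieties}

\begin{proof}[Proof of Theorem~\ref{thm:kummer}]
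Choose $S$ and $\cA$ as above, so that $L$ is the separable closure of $L_0$, the point $s$ extends to a section, and all endomorphisms of $A$ are defined over $L_0$. The group $\Gamma=\Gal(L/L_0)$ acts on $T_M$ and $\Xi_A$ through $\pi_1(S)$. We use a subscript $\QQ$ for the result of inverting $p$. Let
\[
N\subset(T_M\otimes\Xi_A)_\QQ
\]
be the kernel of the Kummer pairing, and let $W\subset(\Xi_A)_\QQ$ be its image under $\deg\otimes1$. Both spaces are stable under $\Gamma$, and $\chi\in W$ by hypothesis. We will show that all of $W$ annihilates $D[p^\infty]^0$.

Let $\varphi$ be a Frobenius element at a closed point of $S$, with residue field of order $q$. The module $\Xi_A$ is the \'etale Tate module of the dual abelian variety. So the eigenvalues of $\varphi$ on both $T_A$ and $\Xi_A$ are Weil numbers of absolute value $q^{1/2}$. It follows that there is a unique $\tau_0\in(T_M)_\QQ$ of degree $1$ fixed by $\varphi$. The eigenvalues of $\varphi$ on $\tau_0\otimes\Xi_A$ and on $T_A\otimes\Xi_A$ have absolute values $q^{1/2}$ and $q$, respectively, so $N$ is the direct sum of its intersections with the spans of these two modules. Hence $\tau_0\otimes W\subset N$. If $T_1\subset(T_M)_\QQ$ is the span of the $\Gamma$-orbit of $\tau_0$, then
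\[
T_1\otimes W\subset N .
\]

We now construct a $p$-divisible subgroup of $M$. Let $H\subset M^0$ be the common kernel of the characters in $W\cap\Xi_A$. Let $M'\subset M$ be the preimage of the \'etale $p$-divisible group with Tate module $T_1\cap T_M$. The connected--\'etale sequence of $M'/H$ splits over $L$, because all of the torsors that define it are trivial. The splitting is unique, so it descends to $L_0$. It extends over $S$, since a generic section of a finite scheme over a normal base extends. We obtain a $p$-divisible subgroup $M_1\subset M$ over $S$, with connected part $H$, which maps onto $\QQ_p/\ZZ_p$.

Apply (c) to $\cN=\DD(M_1)$ inside $\DD(M)$. The overconvergent subobject $\overline\cN$ has slope zero part $\DD(H)$ and maps onto $\DD(\QQ_p/\ZZ_p)$. Put
\[
\cP=\overline\cN\cap\DD(\cA[p^\infty]).
\]
By (b), this is a direct summand of $\DD(\cA[p^\infty])$. By (a), it is the kernel of an idempotent $\epsilon\in\End(A)\otimes\QQ_p$. We extend $\epsilon$ to a morphism $\DD(M)\to\DD(\cA[p^\infty])$ by making it zero on $\overline\cN$. By (a) again, some multiple $p^a\epsilon$ extends to a homomorphism $M\to A[p^\infty]$. Therefore $p^a\epsilon$ kills the class of $s$ in $H^1(L_0,A[p^n])$, for every $n$. The group $A(L_0)/p^nA(L_0)$ embeds in this cohomology group, and $A(L_0)$ is finitely generated by the Lang--N\'eron theorem. Hence
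\[
\epsilon s=0\quad\text{in } A(L_0)\otimes\QQ_p .
\]
The annihilator of $s$ in $\End(A)\otimes\QQ$ consists of the elements that vanish on $D$, and it spans the annihilator of $s$ in $\End(A)\otimes\QQ_p$. So $\epsilon$ vanishes on $D[p^\infty]$. Comparing slope zero parts gives $D[p^\infty]^0\subset H$, as required.
\end{proof}

\subsection{An Ax--Schanuel theorem}
The following statement contains Theorem~\ref{ax-schanuel}, which is obtained by taking $A'=0$ and using the last paragraph of Section~\ref{sec:pairing}. The auxiliary variety $A'$ is needed only for Theorem~\ref{elliptic}.

\begin{thm}\label{thm:as}
Let $\LL$ be separably closed, with $\FF=\bigcap_n\LL^{p^n}$, and let $L\subset\LL$ be a closed function field over $k$. Let $(A,s)$ be a generating pair over $L$, and let $A'$ be an ordinary abelian variety over $L$. Suppose that, for some $\tau\in T_M$ of degree $1$, the image of $\<\tau,\Xi_A\>$ in $\widehat\LL$ is contained in the image of $Q(A')$. Then there is an abelian subvariety $B\subset A$ such that $k\<A/B,s\>\subset\FF$ and
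\[
\dim B\leq\trdeg(L\FF/\FF)-e(L,\LL).
\]
\end{thm}

\begin{proof}
Let $r$ be the right hand side, and let $g=\dim A$. The fields $\FF$ and $F=L^{\alg}\cap\FF$ are algebraically closed. After adjoining finitely many elements of $\FF$ to $L$ and taking the separable closure, we may assume that $\trdeg(LF/F)=\trdeg(L\FF/\FF)$.

Choose a linear map $\lambda:\Xi_A\to Q(A')$ such that the classes
\[
u(\chi)=\<\tau,\chi\>-\lambda(\chi)\in\widehat L
\]
vanish in $\widehat\LL$. Let $\Xi_0$ consist of those $\chi$ for which $u(\chi)$ already vanishes in $\widehat{LF}$. By Proposition~\ref{prop:ax}, applied to $LF$, the rank of $\Xi_0$ is at least $g-r$.

Choose an automorphism $\sigma$ of $\Omega$ over $F$ such that $L^{\alg}$ and $\sigma L^{\alg}$ are algebraically independent over $F$. Over the separable closure of $L\cdot\sigma L$, consider the pair
\[
\big(A\times\sigma A\times A'\times\sigma A',\ (s,\sigma s,0,0)\big).
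\]
For $\chi\in\Xi_0$, Proposition~\ref{prop:constants} gives $u(\chi)=\sigma u(\chi)$, and so
\[
\<\tau,\chi\>-\<\sigma\tau,\sigma\chi\>\in Q(A'\times\sigma A').
\]
By Theorem~\ref{thm:kummer}, the character $(\chi,-\sigma\chi)$ is trivial on $D[p^\infty]^0$, where $D\subset A\times\sigma A$ is generated by $(s,\sigma s)$. Hence $\dim D\leq 2g-(g-r)=g+r$.

Since $s$ generates $A$, the variety $D$ maps onto both factors. Let $B\subset A$ be the reduced identity component of the kernel of $D\to\sigma A$. Then $\dim B\leq r$. The map $D/B\to\sigma A$ is an isogeny and $D/B\to A/B$ is surjective. Lemma~\ref{lem:field} now gives
\[
k\<A/B,s\>\subset k\<A,s\>\cap k\<\sigma A,\sigma s\>\subset L^{\alg}\cap\sigma L^{\alg}=F. \qedhere
\]
\end{proof}

\section{Dimensions of torsion loci and lifting}\label{sec:torsion}

Throughout this section, each irreducible variety under discussion carries an ordinary abelian scheme $\cA$ with a generating section $s$. The numbers $\rho_F$ refer to the pair at the geometric generic point.

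\subsection{Bounds on dimension}
The lower bound on the dimension of a torsion locus is elementary.

\begin{lem}\label{lem:lower}
Let $Y$ be an irreducible variety over an algebraically closed field $F$. There is a dense open subset $U\subset Y$ such that, for every $n\geq1$, each component of $\{ns=0\}$ that meets $U$ has codimension at most $\rho_F$.
\end{lem}

\begin{proof}
Choose $B$ attaining the minimum that defines $\rho_F$. For a suitable $U$, there is a finite surjection $Y'\to U$, with $Y'$ irreducible, over which $B$ extends to an abelian subscheme $\cB$ and the pair $(\cA/\cB,s)$ is classified by a morphism $\mu$ to a universal abelian variety. The image of $\mu$ has dimension $d_F(B)$.

Suppose $ns(y)=0$, with $y\in Y'(F)$. Each component of the fiber of $\mu$ through $y$ has codimension at most $d_F(B)$. Along the reduced fiber, the pair $(\cA/\cB,s)$ is constant, so $ns$ is a section of $\cB$. Its zero locus there is locally defined by $\dim B$ equations. Thus $\{ns=0\}$ has codimension at most $\rho_F$ at $y$, and the same is true at the image of $y$ in $U$.
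\end{proof}

The opposite bound is where we use Theorem~\ref{thm:as}. We need it uniformly in families.

\begin{prop}\label{prop:upper}
Let $\cX\to\cY$ be a dominant morphism of irreducible varieties over $k$, and let $\kappa$ be the algebraic closure of $k(\cY)$. For each $m\geq0$, there is a dense open subset $U\subset\cX$ with the following property. If $Z$ is an irreducible subvariety of a closed fiber of $U\to\cY$, and $p^ms|_Z$ is torsion of order prime to $p$, then
\[
\dim Z\leq\dim\cX-\dim\cY-\rho_\kappa .
\]
\end{prop}

\begin{proof}
We may assume that $\cX$ is affine and, by Lemma~\ref{lem:field}, that $m=0$. Suppose that no such $U$ exists. Since $k$ is countable, there is a sequence of subvarieties $Z_i$ that violate the bound, all of the same dimension $e$, such that each proper closed subset of $\cX$ contains only finitely many of them. Let $L_i$ be the separable closure of $k(Z_i)$, and let $\LL$ be a nonprincipal ultraproduct of the $L_i$. This field is separably closed. Restriction of functions embeds $k(\cX)$ in $\LL$, and we let $L\subset\LL$ be its separable closure.

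Among a finite set of coordinates on $\cX$, some $e$ are $p$-independent in $L_i$ for almost all $i$, in the sense of the ultrafilter. Hence $e(L,\LL)\geq e$. Functions on $\cY$ are constant on each $Z_i$, so $\kappa$ is contained in $\FF=\bigcap_n\LL^{p^n}$. Finally, a torsion point of order prime to $p$ is divisible by $p^n$ within the group that it generates. Therefore $s\in p^nA(\LL)$ for all $n$.

Apply Theorem~\ref{thm:as} with $A'=0$. It gives a subvariety $B$ such that $\kappa\cdot k\<A/B,s\>$ is contained in $L^{\alg}\cap\FF$ and
\[
\dim B+e\leq\trdeg(L\FF/\FF)\leq\dim\cX-\dim\cY-d_\kappa(B).
\]
So $e\leq\dim\cX-\dim\cY-\rho_\kappa$, a contradiction.
\end{proof}

\subsection{Lifting from finite fields}
The next lemma supplies points to which Proposition~\ref{prop:upper} applies.

\begin{lem}\label{lem:chebotarev}
Let $\cX$ be an irreducible variety over $k$. For some $m$, the points $x\in\cX(k)$ such that $p^ms(x)$ has order prime to $p$ are Zariski dense.
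\end{lem}

\begin{proof}
We may assume that $\cX$ is smooth. Descend $\cX$, $\cA$ and $s$ to a finite field. If $\varphi_x$ is the Frobenius element at a closed point $x$, then the $p$-primary part of the group of rational points of $\cA_x$ is isomorphic to the finite group $T_A/(\varphi_x-1)T_A$. Let $p^m$ be its order at one closed point. The condition that $\det(\varphi-1\,|\,T_A)$ has valuation $m$ depends only on the conjugacy class of $\varphi$ in a finite quotient of the fundamental group. By the Chebotarev density theorem, it holds at a Zariski dense set of closed points.
\end{proof}

We lift these points by showing that their torsion loci meet the special fiber in the expected dimension. See \cite[Appendix~B]{OP} for a general form of this lifting principle, and Fakhruddin \cite{Fak} for its use in lifting periodic points from finite fields.

\begin{proof}[Proof of Theorem~\ref{main}]
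After shrinking $X$, we can descend $(X,\cA,s)$ to a finitely generated extension $k(\cY)$ of $k$, and spread it out to a dominant morphism $\cX\to\cY$ of irreducible varieties over $k$, with an ordinary abelian scheme and a section over $\cX$. The loci $\{ns=0\}$ are defined over $k(\cY)$. So neither (1) nor the numbers $d_K(B)$ change if we replace $K$ by the algebraic closure of $k(\cY)$, and we do so. Then $X$ and $\cX$ have the same geometric generic point. We must show that (1) is equivalent to \eqref{eq:rho}.

Assume (1). Let $U_1\subset X$ be given by Lemma~\ref{lem:lower} over $K$, and let $U_2\subset\cX$ be given by Proposition~\ref{prop:upper} for the morphism from $\cX$ to a point. Choose $x\in\Tors'(p^ms)\cap U_1$ lying over $U_2$, and let $n$ be the order of $s(x)$. A component $Z$ of $\{ns=0\}$ through $x$ has codimension at most $\rho_K$ in $X$. The closure of its image in $\cX$ has the same codimension and meets $U_2$, so this codimension is at least $\rho_k$. Hence $\rho_k\leq\rho_K$, and \eqref{eq:rho} holds.

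Conversely, assume $\rho_K=\rho_k=\rho$. Choose $m$ as in Lemma~\ref{lem:chebotarev}. Let $V\subset\cX$ be any dense open subset contained in the open sets given by Lemma~\ref{lem:lower} over $k$ and by Proposition~\ref{prop:upper} for $\cX\to\cY$. Choose $x\in V(k)$ such that $p^ms(x)$ has order prime to $p$, and let $n$ be the order of $s(x)$. Let $\cZ$ be a component of $\{ns=0\}\cap V$ through $x$. Then
\[
\dim\cZ\geq\dim\cX-\rho,
\]
whereas the fiber of $\cZ\to\cY$ through $x$ has dimension at most $\dim\cX-\dim\cY-\rho$. Therefore $\cZ$ dominates $\cY$, and there is a point of $\Tors'(p^ms)$ lying over $V$. Every dense open subset of $X$ contains the preimage of such a $V$, so (1) holds.
\end{proof}

\subsection{Torsion of arbitrary order on elliptic curves}
A torsion point of order divisible by $p$ need not be infinitely $p$-divisible. On an elliptic curve, the following lemma is a sufficient substitute.

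\begin{lem}\label{lem:p-torsion}
Let $E$ be an ordinary elliptic curve over a separably closed field $L$, and let $s\in E(L)$ have order $p^mn$, with $n$ prime to $p$. There is an elliptic curve $E'$ over $L$ such that $j(E)=j(E')^{p^m}$ and $\<T_M,\Xi_E\>\subset Q(E')$.
\end{lem}

\begin{proof}
Let $E'$ be the quotient of $E$ by the subgroup generated by $ns$. The dual isogeny has connected kernel of order $p^m$, so $E\cong E'^{(p^m)}$. Frobenius acts on $\widehat L$ as multiplication by $p$, and hence $Q(E)=p^mQ(E')$. The relation $p^mns=0$ gives a homomorphism $\QQ_p/\ZZ_p\to M$, and so an element of $T_M$ of degree $p^mn$ that pairs trivially with $\Xi_E$. Therefore $p^m\<T_M,\Xi_E\>\subset Q(E)$. The lemma follows because $\widehat L$ is torsion-free.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{elliptic}]
Spread $X$ out to $\cX\to\cY$ as before, and let $d=\dim\cX$. Write $A=E_1\times\dots\times E_g$ and $j_\nu=j(E_\nu)$. The points of $\Tors(s)$ give infinitely many prime divisors $Z_i\subset\cX$ along which $s$ is torsion. Form $L\subset\LL$ and $\FF$ as in the proof of Proposition~\ref{prop:upper}, and let $F=L^{\alg}\cap\FF$. Since
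\[
d-1\leq e(L,\LL)\leq\trdeg(L\FF/\FF)\leq d-\trdeg(F/k),
\]
the field $F$ has transcendence degree at most $1$.

Apply Lemma~\ref{lem:p-torsion} to each factor over each $L_i$, with exponents $m_{i\nu}$. The ultraproducts of the resulting curves are ordinary elliptic curves $E'_\nu$ over $\LL$, with invariants $j'_\nu$. Their product $A'$ is defined over the separable closure $L'$ of $L(j'_1,\dots,j'_g)$. Modulo any fixed power of $p$, the conclusion of the lemma concerns torsors under group schemes of bounded order, so it passes to the ultraproduct. Since $Q(A')$ is compact, we conclude that $\<T_M,\Xi_A\>$ lies in the image of $Q(A')$ in $\widehat\LL$.

We claim that
\begin{equation}\label{eq:twist}
\trdeg(L'\FF/\FF)\leq d .
\end{equation}
If the sequence $m_{i\nu}$ is bounded along the ultrafilter, then $j'_\nu$ is algebraic over $L$. If $j_\nu\in k$, then $j'_\nu\in\FF$. For each remaining index, $j_\nu$ is a nonconstant element of $F$. If there are no such indices, the claim is clear. Otherwise $\trdeg(L\FF/\FF)\leq d-1$. Number the factors so that $\nu=1$ has the largest exponent among the remaining indices, for almost all $i$. For any remaining $\nu$, there is an irreducible polynomial $P$ over $\FF_p$, involving both variables, with $P(j_1,j_\nu)=0$. Taking $p^{m_{i\nu}}$th roots in each $L_i$ gives $P(c,j'_\nu)=0$, where $c$ is obtained from $j'_1$ by raising its $i$th component to the power $p^{m_{i1}-m_{i\nu}}$. The element $c$ is a power of $j'_1$ if these exponents are bounded, and lies in $\FF$ if they are not. So $j'_\nu$ is algebraic over $\FF(j'_1)$, and this proves \eqref{eq:twist}.

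Theorem~\ref{thm:as}, applied to $L'$, now gives $B\subset A$ with $\dim B\leq1$ and $k\<A/B,s\>\subset F$. Since $g\geq2$, the image of $s$ in $A/B$ is not torsion. So $k\<A/B,s\>$ is not $k$, and it must equal $F$ and have transcendence degree $1$. On a finite cover of an open subset of $\cX$, the pair $(A/B,s)$ is therefore pulled back from a curve, over which the section is not torsion. No component of the preimage of $Z_i$ can dominate this curve. Hence each element of $k(\cX)\cap F$ is constant on almost every $Z_i$. It follows that $j'_\nu\in\FF$ for each of the remaining indices above, and \eqref{eq:twist} improves to $\trdeg(L'\FF/\FF)\leq d-1$. A second application of Theorem~\ref{thm:as} gives $k\<A,s\>\subset F$, so $d_k(0)\leq1$.

Finally, $d_K(0)$ is not zero. Otherwise the pair would be constant on a finite cover of an open subset of $X$, and $\Tors(s)$ would be finite. So $d_K(0)=d_k(0)$, and $X_0$ is defined over $k$.
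\end{proof}

\section{Examples}

We begin with the analogue of the original example of Masser and Zannier \cite{MZ10}.

\begin{ex}\label{ex:legendre}
Let $p$ be odd, and let $E$ be the Legendre curve $y^2=x(x-1)(x-\lambda)$. For $a\in K\smallsetminus\{0,1\}$, let $P_a$ be a point with abscissa $a$. Its field of definition is a separable quadratic extension of $K(\lambda)$, ramified at the place $\lambda=a$ of good reduction. Prime-to-$p$ torsion is unramified there, and $E$ has no separable point of order $p$ because $j(E)$ is not a $p$th power. So $P_a$ is not torsion. For $a\neq b$ the two quadratic extensions are different, and it follows that $(P_a,P_b)$ generates $E\times E$.

The field $k\<E\times E,(P_a,P_b)\>$ is the algebraic closure of $k(\lambda,a,b)$. By Theorem~\ref{elliptic}, if $a$ and $b$ are not both in $k$, then there are only finitely many $\lambda\in K$ at which $P_a$ and $P_b$ are both torsion. If they are both in $k$, every $\lambda\in k\smallsetminus\{0,1\}$ has this property.
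\end{ex}

When $A$ has no proper quotients, the criterion depends only on $X_0$.

\begin{ex}
Suppose $A$ is simple. Then $\Tors'(p^ms)$ is dense for some $m$ if and only if either $\dim X_0\geq g$ or $X_0$ is defined over $k$. No separability hypothesis on the map from $X$ to $X_0$ is needed, and no condition is imposed on the Kodaira--Spencer map.
\end{ex}

The last example shows that one must allow quotients in Theorem~\ref{basic}, and must require extremality in Theorem~\ref{main}.

\begin{ex}
Let $C$ be a curve of genus $2$ over $k$, embedded in its Jacobian $J$, and assume that $J$ is simple and ordinary. Let $a\notin k$, and let $X$ be the product of $C$ with a curve over which $(E,P_a)$ is defined. For $A=J\times E$, the subvariety $B=E$ is extremal, with $\dim B+\dim X_B=2$, and $X_B\cong C$ is defined over $k$. So a multiple of the section has dense prime-to-$p$ torsion values, although $\dim X<g$ and $X_0$ is not defined over $k$.

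Now replace $(E,P_a)$ by the pair $(E\times E,(P_a,P_b))$ of Example~\ref{ex:legendre}. The quotient $J$ still comes from a finite field, but the torsion values lie on finitely many copies of $C$. Here $B=E\times E$ gives $\dim B+\dim X_B=3$, while $B=0$ gives $2$, so the subvariety that defines this quotient is not extremal.
\end{ex}

\end{document}
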